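# Public-Key Encryption from Gaussian Estimation with a Negative Spike: Recovery Reductions and Time–Noise Tradeoffs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study whether the computational hardness of Gaussian estimation problems is enough, by itself, for public-key encryption. The data are $n\le d$ Gaussian vectors in $\mathbb R^d$. Their variance is at most $\varepsilon$ in the direction of a hidden vector $v\in\{0,\pm1\}^d$ with $k$ nonzero entries, and all but one of the covariance eigenvalues are bounded below. We construct an encryption scheme whose public key consists of such data sets. Under mild conditions, any successful attack yields an estimator that recovers all but $o(k)$ entries of $\pm v$ in time $\exp(O(k\varepsilon^{n/d}))\,\mathrm{poly}(d)$. No second assumption is used, and only estimation, rather than detection, has to be hard. When $n$ and $k$ are proportional to $d$, the noise level may tend to zero arbitrarily slowly. The result covers the negatively spiked Wishart model, negative-spike sparse PCA, regression with discrete coefficients, sparse CCA, and the clustering of two Gaussians with unknown covariance. In several regimes, hardness for polynomial time suffices. We also obtain an unconditional Arthur–Merlin refutation for the nearest Boolean vector problem, at distances polynomially larger than previously known.

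## 1 Introduction

Many high-dimensional models have a range of sample sizes in which estimation is possible but no efficient estimator is known. A basic example is the negatively spiked Wishart model
$$
Z_1,\dots,Z_n\overset{\text{iid}}{\sim}\mathcal N\Big(0,\;I_d-(1-\varepsilon)\frac{vv^\top}{k}\Big),\qquad v\in\{0,\pm1\}^d,\quad \|v\|^2=k. \tag{1}
$$
When $n$ is a fixed fraction of $d$, the sample covariance has a large kernel, and its bottom eigenvectors do not single out $v$. The conjectured hardness of (1) underlies lower bounds for certifying the Sherrington–Kirkpatrick Hamiltonian [6], for improper sparse regression [13, 23], and for learning Gaussian graphical models [23].

Hardness of this kind can also be put to use. A hard planted problem gives a one-way function, and hence private-key cryptography [22]. Public-key encryption does not follow from one-way functions in a black-box way [21], and it is known from only a few families of assumptions [7]. Applebaum, Barak and Wigderson [5] began the program of deriving it from natural planted problems.

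Existing results in this program do not cover (1). Schemes based on planted subgraphs need a second assumption about noisy linear equations or local pseudorandom generators [5, 18]. For real-valued data, Bogdanov et al. [8] use the hardness of detecting a Gaussian mixture with many periodically spaced components. Bogdanov and Rosen [10] adapt lattice encryption to a planted Boolean vector, at a very small inverse-polynomial noise level. Sparse spikes, slowly vanishing noise, and the hardness of estimation lie outside these results. We therefore ask:

> *Does the hardness of estimating $v$ in model (1), or in related Gaussian models, imply public-key encryption without any further assumption?*

### 1.1 Major Contributions

We answer this question affirmatively for vanishing noise, with an explicit bound on the hardness required.

*Encryption from hardness of estimation.* We give one scheme for all Gaussian models that have a single low-variance direction close to a vector in $\{0,\pm1\}^d$. Under mild conditions, it is secure unless $v$ can be almost entirely recovered, with probability tending to one, in time $\exp(O(k\varepsilon^{n/d}))\,\mathrm{poly}(d)$. The prior may be any efficiently samplable distribution, and the rest of the covariance may be unknown.

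*Consequences for standard models.* For the dense spike with $n=\alpha d$, the relevant time is $\exp(O(\varepsilon^\alpha d))$. This is subexponential whenever $\varepsilon\to0$. For a sparse spike at the noise level $\varepsilon\asymp1/k$ used in [13, 23], it is $\exp(O(k^{1-\alpha}))$. With slightly smaller noise and $n$ close to $d$, it is polynomial. The hardness assumption of [13], applied at quasi-polynomially small noise, also gives public-key encryption. We know of no earlier scheme based on sparse PCA or sparse CCA.

*Interactive refutation.* A polynomial-time verifier can be convinced that a random subspace of $\mathbb R^d$ of dimension $p\le d/\log d$ is $\gamma\sqrt d$-far from $\{\pm1\}^d$, for any $\gamma=o(d^{-1/2})$. The protocol of [10] requires $\gamma\ll d^{-1}p^{-3/2}$.

### 1.2 Related literature

*Encryption from planted problems.* Besides its graph-based schemes, [5] gives a scheme from sparse linear equations with low noise. Bogdanov, Kothari and Rosen [9] combine two proposals of [5] and analyze the result by the low-degree method. Ghosal et al. [18] use the standard planted clique problem together with noisy linear equations over expanders. All of these involve a problem over a finite field or a local generator.

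*Lattice methods.* Our scheme belongs to the family of Ajtai and Dwork [4] and Regev [30], which includes the subset-sum scheme of [25]. The closest works are [8, 10]. For a dense planted vector at sufficiently small inverse-polynomial noise, encryption from the hardness of *detection* is essentially implicit in them. A related search problem on Gaussian matrices gives collision resistance [11].

We borrow several tools. Fourier bounds for Gaussians modulo a lattice come from [29], and the cosine statistic comes from [2]. Aggarwal et al. [1] showed that subexponential running time can compensate for a smaller approximation factor in lattice protocols and encryption. We find large Fourier coefficients as in [20, 24], a method applied to knapsack problems in [28], and we amplify hardness as in [33]. What we add is a concentration bound for the ciphertext spectrum under the *planted* law, and a random parity mask that removes the frequencies near zero.

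*Computational gaps in Gaussian models.* Gaps have been conjectured for regression with binary coefficients [17] and for clustering with unknown covariance [14]. Lattice reduction solves such problems when the noise is exponentially small [15, 34]. Our examples concern much larger noise. Brennan and Bresler [12] reduce a variant of planted clique to negative-spike sparse PCA with a weak spike, which lies outside our regime.

### 1.3 Organization of the paper

Section 2 gives the model and previews the results. Section 3 presents the scheme and the main theorem, and Section 4 applies them to specific models. Section 5 contains low-degree bounds and the refutation protocol. Section 6 discusses limitations. Proofs are in the supplement.

### 1.4 Notation

We write $\|\cdot\|$ for the Euclidean norm and $\mathcal V_k=\{v\in\{0,\pm1\}^d:\|v\|^2=k\}$. The second smallest eigenvalue of $\Sigma$ is $\lambda_2(\Sigma)$. For a function $F$ on $\mathbb T^d=(\mathbb R/\mathbb Z)^d$, we set $\hat F(z)=\int F(c)e^{-2\pi i\langle z,c\rangle}dc$. Logarithms are natural, and limits are taken as $d\to\infty$.

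## 2 Preliminaries and Preview

### 2.1 Problem setup

The parameters $n,k,\varepsilon$ are efficiently computable functions of $d$, with $n\le d$, $n\to\infty$ and $\log(1/\varepsilon)\le\mathrm{poly}(d)$. A pair $(v,\Sigma)$ is drawn from a prior. The data matrix $Z\in\mathbb R^{n\times d}$ then has independent rows with law $\mathcal N(0,\Sigma)$.

**Condition 1.** For a constant $c_0\in(0,1]$, almost surely
$$
v\in\mathcal V_k,\qquad v^\top\Sigma v\le\varepsilon k,\qquad \lambda_2(\Sigma)\ge c_0 .
$$
The pair $(v,Z)$ can be sampled in time polynomial in $d$ and the number of bits of precision.

Running times are measured by an efficiently computable sequence $K=K(d)$.

**Condition 2.** With $C_0=1200/c_0$,
$$
K\ge C_0\max\{k\varepsilon^{n/d},\log d\},\qquad K=o(k),\qquad k\varepsilon\log(ed/K)=o(K).
$$

Suppose that $n\le(1-c)d$ for a constant $c>0$. Then Condition 2 holds for
$$
K=C_0\big(k\varepsilon^{n/d}+\log d\big), \tag{2}
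$$
provided that $\varepsilon^{n/d}\to0$, $\log d=o(k)$ and $\varepsilon^{c}\log(ed/k)\to0$. Indeed, $k\varepsilon\log(ed/K)/K\le\varepsilon^c\log(ed/(k\varepsilon))\to0$. Any larger $K=o(k)$ also satisfies the condition.

We use the derived quantities
$$
a=\frac Kk,\qquad b=\frac a\varepsilon,\qquad \ell=\log\frac{ed}{K},\qquad R=\frac K\ell,\qquad \lambda=\lceil e^K\rceil .
$$
Condition 2 gives $a\to0$, $\ell\to\infty$, $b/\ell\to\infty$ and $R=o(k)$.

### 2.2 Hardness and security

An estimator $\hat v(Z)$ *succeeds* if $\hat v\in\mathcal V_k$ and $\min_\pm\|\hat v\pm v\|^2\le R$.

**Definition 1.** The model is *$K$-hard* if every randomized estimator running in time $e^{O(K)}$ satisfies $\limsup_d\mathbb P(\text{success})<1$.

For $K\asymp\log d$, this is hardness for polynomial time. The definition allows detection and partial recovery to be easy.

A *public-key encryption scheme* consists of key generation, encryption of one bit, and decryption. Each runs in time $\mathrm{poly}(\lambda)$, and decryption errs with probability $\lambda^{-\omega(1)}$. The scheme is *secure* if every $\mathrm{poly}(\lambda)$-time adversary, given the public key and an encryption of a uniform bit, guesses the bit with advantage $\lambda^{-\omega(1)}$. This is the usual chosen-plaintext security for bits.

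We index the scheme by $d$ and assume $K(d+1)=O(K(d))$. Every large security parameter is then polynomially related to some $\lambda(d)$. All results also hold when both estimators and adversaries are nonuniform.

### 2.3 Informal theorem map

In each row of Table 1, public-key encryption exists unless the hidden vector can be estimated in the stated time.

**Table 1.** Summary of the tradeoffs. Here $\alpha\in(0,1)$ is fixed, and polynomial factors are omitted.

| Setting | Time |
|---|---|
| Model (1), $k=d$, $n=\alpha d$, $\varepsilon\to0$ | $\exp(O(\varepsilon^\alpha d))$ |
| Model (1), $n=\alpha d$, $\varepsilon=1/k$ | $\exp(O(k^{1-\alpha}))$ |
| Model (1), $n=d-d/\log d$, $\varepsilon=o(1/k)$ | polynomial |
| Regression, $\beta\in\{\pm1\}^p$, $n=\alpha p$ | $\exp(O(p\,\mathrm{SNR}^{-\alpha}))$ |
| Sparse CCA, correlation $1-\varepsilon$, $n=\alpha d$ | $\exp(O(k\varepsilon^\alpha))$ |
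| Clustering $2p$ points in $\mathbb R^p$ | $\exp(O(p/\sqrt{\mathrm{SNR}}))$ |

## 3 Encryption from Hardness of Estimation

### 3.1 The general reduction

**Theorem 1.** *Under Conditions 1 and 2, the scheme of Section 3.2 has the following properties.*

1. *Correctness: It runs in time $\mathrm{poly}(\lambda)$ and has decryption error $\lambda^{-\omega(1)}$.*
2. *Recovery: Suppose that a $\mathrm{poly}(\lambda)$-time adversary has advantage $\lambda^{-O(1)}$ for all $d$ in an infinite set. Then an estimator running in time $e^{O(K)}$ succeeds with probability $1-o(1)$ along that set. On data with law $\mathcal N(0,I_d)^{\otimes n}$, the same estimator returns no vector with probability $1-o(1)$.*

*In particular, if the model is $K$-hard, then secure public-key encryption exists.*

The last sentence of part 2 shows that hardness of detection against $\mathcal N(0,I_d)$ is also sufficient.

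### 3.2 Construction via parity masks

Given $Z$, put $A^\circ=Z+\sqrt\varepsilon\,W$, where $W$ has independent standard normal entries. Round $A^\circ$ to a matrix $A$ on a dyadic grid, changing each entry by at most $\sqrt\varepsilon/(10\sqrt d)$. Define
$$
q_A(z)=a\|z\|^2+\frac bn\|Az\|^2,\qquad h=\lfloor R\rfloor+1,\qquad L=d\lambda,\qquad N=\lambda^{20}.
$$

A *packet* for a bit $\mu$ under $A$ is a pair $(J,c)$ generated as follows. Choose a uniform $h$-subset $J\subset[d]$. Choose $w\in\{0,1\}^d$ uniformly among the vectors supported in $J$ with $\sum_jw_j\equiv\mu\pmod 2$. With independent $g\sim\mathcal N(0,I_n)$ and $g'\sim\mathcal N(0,I_d)$, set
$$
c=\frac{\sqrt{b/n}\,A^\top g+\sqrt a\,g'}{\pi\sqrt2}+\frac w2\pmod 1. \tag{3}
$$

- *Key generation.* Draw $(v,A)$ repeatedly until $q_A(v)\le7K$, giving up after $\lambda$ attempts. Do this $L$ times independently. The public key is $(A_1,\dots,A_L)$, and the secret key is $(v_1,\dots,v_L)$.
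- *Encryption.* Split the message into uniform shares $\mu_1,\dots,\mu_L$ whose sum modulo 2 is the message. For each $i$, send $N$ independent packets for $\mu_i$ under $A_i$. Round every coordinate of $c$ down to a multiple of $\lambda^{-12}$.
- *Decryption.* For each $i$, sum $\mathbf 1\{J\subset\operatorname{supp}v_i\}\cos(2\pi\langle v_i,c\rangle)$ over its packets. Decode $\mu_i$ as $0$ if the sum is positive and as $1$ otherwise. Add the shares modulo 2.

### 3.3 Proof idea of the reduction

The packet laws for $\mu=0$ and $\mu=1$ differ only at frequencies $z\in\mathbb Z^d$ that are odd on all of $J$. At such a frequency, their Fourier coefficients are $\pm e^{-q_A(z)}$. The vector $v$ is one of these frequencies with probability $e^{-O(K)}$, and $q_A(v)=O(K)$. This allows decryption.

The main step shows that almost all of the squared Fourier mass lies within distance $\sqrt R$ of the integer multiples of $v$. The form $q_A$ is of order $b$ in $n$ directions and equals $a$ in the others. Long frequencies are therefore negligible once $a^{1-n/d}b^{n/d}$ exceeds a large constant. This is the origin of the exponent $k\varepsilon^{n/d}$.

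The frequencies near zero are not negligible, and they say nothing about $v$. The mask removes them, because a vector that is odd on $J$ has more than $R$ nonzero entries. A successful adversary must therefore have a large Fourier coefficient near a *nonzero* multiple of $v$. We locate this coefficient by querying the adversary.

## 4 Consequences for Specific Models

### 4.1 Negatively spiked Wishart and sparse PCA

Model (1) satisfies Condition 1 with $c_0=1$, for any efficiently samplable prior on $\mathcal V_k$.

**Corollary 1.** *Fix $\alpha\in(0,1)$ and $\rho\in(1/2,1]$. Secure public-key encryption exists if model (1) is $K$-hard in any one of the following cases.*

1. *$k=d$, $n=\lceil\alpha d\rceil$, $\varepsilon\to0$, and $K=C_0(\varepsilon^\alpha d+\log d)$.*
2. *$k=\lceil d^\rho\rceil$, $n=\lceil\alpha d\rceil$, $\varepsilon=1/k$, and $K=C_0k^{1-\alpha}$.*
3. *$k=\lceil d^\rho\rceil$, $n=d-\lfloor d/\log d\rfloor$, $\varepsilon=o(1/k)$, and $K=C_0\log d$.*
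4. *$k=\lceil d^\rho\rceil$, $n\le d/2$, $\varepsilon=k^{-d/n}$, and $K=C_0\log d$.*

The precision matrix in (1) is $I_d+tvv^\top$ with $t=(1-\varepsilon)/(\varepsilon k)$. Case 3 thus concerns finding a planted $k$-clique in a Gaussian graphical model in polynomial time, where the edge strength $t$ may diverge arbitrarily slowly.

Buhai, Ding and Tiegel [13] assume that detection is hard at every spike strength when $n=o(\min\{d,k^{2-\delta}\})$. Case 4 with $n=\lceil d/\log\log d\rceil$ lies in that range. It uses only hardness for polynomial time, for all large $d$, at the noise level $\varepsilon=d^{-O(\log\log d)}$.

### 4.2 Regression, sparse CCA and clustering

**Corollary 2.** *Consider one of the following problems, with an efficiently samplable prior, and let $K$ satisfy Condition 2. If the problem is $K$-hard, then secure public-key encryption exists.*

1. *Regression: Observe $n$ pairs $(x,y)$ with $x\sim\mathcal N(0,\Gamma)$ and $y\mid x\sim\mathcal N(x^\top\beta,\sigma^2)$. Here $\Gamma\succeq c_0I_p$, and $\beta\in\{0,\pm1\}^p$ has $k-1$ nonzero entries. Take $d=p+1$, $v=(\beta,-1)$ and $\varepsilon=\sigma^2/k$.*
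2. *Sparse CCA: Observe $n$ jointly Gaussian pairs of standard normal vectors in $\mathbb R^p$ with cross-covariance $(1-\varepsilon)u_1u_2^\top$. Each $u_i$ has $s$ nonzero entries, equal to $\pm s^{-1/2}$. Take $d=2p$, $k=2s$ and $v=\sqrt s\,(u_1,-u_2)$.*
3. *Clustering: Observe $d>p$ independent points $x_i\sim\mathcal N(v_i\theta,\Gamma)$ in $\mathbb R^p$, with labels $v\in\{\pm1\}^d$ and $\mathrm{SNR}=\theta^\top\Gamma^{-1}\theta$ known. Take $k=d$, $n=d-p$ and $\varepsilon=2/\mathrm{SNR}$.*

As an example, take $\Gamma=I_p$, $\beta\in\{\pm1\}^p$ and $n=\lceil d/3\rceil$ in the regression problem. This is below the threshold $p/2$ at which the box relaxation succeeds without noise [26]. With $\mathrm{SNR}=k/\sigma^2\to\infty$, we may take $K\asymp p\,\mathrm{SNR}^{-1/3}+\log p$. Hardness for polynomial time suffices once $\mathrm{SNR}\ge p^3$.

## 5 Benchmarks from Low-Degree Tests and Interactive Proofs

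### 5.1 Low-degree bounds

Let $\mathrm{LD}(D)$ be the squared $L^2$ norm of the projection of the likelihood ratio onto polynomials of degree at most $D$, under the null law $\mathcal N(0,I_d)^{\otimes n}$. The following routine calculation is in the style of [6, 13]. We record it because it is uniform in the noise level.

**Proposition 1.** *Fix $\alpha<1$, and give the hidden vectors uniform supports and signs. Consider model (1) with $n\le\alpha d$, or sparse CCA with $n\le\alpha p$. There is $c>0$ such that $\mathrm{LD}(D)=O(1)$ for all $D\le ck^2/d$, uniformly in $\varepsilon$.*

The low-degree heuristic then predicts that detection takes time $\exp(k^2/(d\,\mathrm{polylog}\,d))$. This exceeds $e^{O(K)}$ in case 1 of Corollary 1 when $\varepsilon=d^{-\delta}$, for every $\delta>0$. It does so in case 2 when $\rho>1/(1+\alpha)$. The prediction is only evidence. It fails at exponentially small noise [15, 34], and the heuristic has other counterexamples [27].

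### 5.2 Interactive refutation

The next result needs no hardness assumption. As in [19], it turns a geometric question into one about statistical distance.

**Theorem 2.** *Under Condition 2 with $c_0=1$, there is an Arthur–Merlin protocol with input $Z\in\mathbb R^{n\times d}$ and verifier time $e^{O(K)}$ such that:*

1. *If some $v\in\mathcal V_k$ has $\|Zv\|^2\le4\varepsilon kn$, then every prover is rejected with probability $1-o(1)$.*
2. *With probability $1-o(1)$ over a standard Gaussian $Z$, some prover is accepted with probability $1-o(1)$.*

**Corollary 3.** *Let $p\le d/\log d$ and $\gamma=o(d^{-1/2})$. There is a polynomial-time Arthur–Merlin protocol that rejects every $p$-dimensional subspace within distance $\gamma\sqrt d$ of $\{\pm1\}^d$, and accepts a uniformly random $p$-dimensional subspace, each with probability $1-o(1)$.*

## 6 Discussion

A strong negative spike along a discrete direction acts as a trapdoor. Consequently, either public-key encryption exists, or each model in Table 1 can be estimated in the stated time for infinitely many dimensions.

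The result has limits. It does not cover a fixed noise level, a positive spike, or planted clique in random graphs. When $n$ is polynomially smaller than $d$, it needs very small noise. The mechanism is geometric, so we do not claim that the assumptions are independent of lattice problems. The scheme establishes feasibility and is not practical.

Two questions follow. The first is whether the exponent $k\varepsilon^{n/d}$ can be reduced when $n\ll d$. The second is whether planted clique reduces to case 3 or case 4 of Corollary 1. Such a reduction would give public-key encryption from planted clique alone.

---

# Supplement

Appendix A proves Theorem 1 from three lemmas. Appendix B proves the remaining results, and Appendix C proves the lemmas.

**Table 2.** Proof map.

| Result | Location | Ingredients |
|---|---|---|
| Theorem 1, correctness | A.2 | Lemma A.2 |
| Theorem 1, recovery | A.3 | Lemmas A.2 and A.3 |
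| Corollaries 1 and 2 | B.1 | Theorem 1 |
| Proposition 1 | B.2 | Overlap moments |
| Theorem 2 and Corollary 3 | B.3 | Lemma A.2 |

Throughout, $d$ is sufficiently large and $\kappa=c_0/2$. Keys and packets are rounded Gaussian variables, so they can be sampled within total variation $2^{-\lambda}$ in time $\mathrm{poly}(\lambda)$. We ignore this error.

## A Proof of the main theorem

### A.1 Auxiliary lemmas

**Lemma A.1.** *At most $e^{2K}$ vectors $u\in\mathbb Z^d$ satisfy $\|u\|^2\le R$. There is a sequence $\Lambda\le d/3$ with $\Lambda/K\to\infty$ such that*
$$
S:=\sum_{u\in\mathbb Z^d:\ \|u\|^2>R}e^{-a\|u\|^2/2}\Big(1+\frac{\kappa b\|u\|^2}{n}\Big)^{-n/2}\le2d\,e^{-3\Lambda}.
$$

Define
$$
T=\{mv+u:\ m\in\mathbb Z,\ |m|\le d,\ u\in\mathbb Z^d,\ \|u\|^2\le R\}.
$$
Then $|T|\le(2d+1)e^{2K}\le e^{3K}$ and $T\subset[-2d,2d]^d$.

**Lemma A.2 (Concentration of the spectrum).**

1. *Under Condition 1, $q_A(v)\le7K$ with probability at least $1-e^{-n/8}$. With probability at least $1-e^{-\Lambda}$,*
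$$
\sum_{z\in\mathbb Z^d\setminus T}e^{-2q_A(z)}\le e^{-\Lambda}. \tag{S.1}
$$
2. *If instead $A^\circ$ has i.i.d. centered normal entries of variance at least one, then with probability at least $1-e^{-\Lambda}$,*
$$
\sum_{z\in\mathbb Z^d:\ \|z\|^2>R}e^{-2q_A(z)}\le e^{-\Lambda}. \tag{S.2}
$$

**Lemma A.3 (after [20, 24]).** *Given oracle access to a measurable $F:\mathbb T^d\to[-1,1]$ and $\tau\in(0,1)$, one can compute a list in time $\mathrm{poly}(d,1/\tau)$ that, with probability at least $1/2$, contains every integer $z\in[-2d,2d]^d$ with $|\hat F(z)|\ge\tau$.*

We also need the Fourier coefficients of a packet. Let $p_{\mu,J}$ be the density of (3) given $J$, and let $O_J=\{z\in\mathbb Z^d:z_j\text{ is odd for all }j\in J\}$. The Gaussian part of $\langle z,c\rangle$ has variance $q_A(z)/(2\pi^2)$. Hence
$$
\mathbb E\big[e^{2\pi i\langle z,c\rangle}\mid J\big]=e^{-q_A(z)}\,\mathbb E(-1)^{\langle z,w\rangle}.
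$$
The last factor is $1$ if $z$ is even on $J$, is $(-1)^\mu$ if $z\in O_J$, and is $0$ otherwise. For bounded $F$, it follows that
$$
\int F\,(p_{0,J}-p_{1,J})=2\sum_{z\in O_J}e^{-q_A(z)}\hat F(z). \tag{S.3}
$$

### A.2 Proof of correctness in Theorem 1

The running time is $\mathrm{poly}(\lambda)$ because $d\le\lambda$. By Lemma A.2, key generation gives up with probability at most $Le^{-n\lambda/8}$. We disregard this negligible event.

Fix a pair with $q_A(v)\le7K$. Since $h\le k$, $K\le k$ and $\ell\le K$,
$$
\mathbb P(J\subset\operatorname{supp}v)=\binom kh\Big/\binom dh\ge\Big(\frac{k}{ed}\Big)^h\ge e^{-\ell(R+1)}\ge e^{-2K}.
$$
On this event $v\in O_J$. Before rounding, each decryption summand therefore has mean
$$
(-1)^\mu\,\mathbb P(J\subset\operatorname{supp}v)\,e^{-q_A(v)},
$$
whose absolute value is at least $\lambda^{-9}$. Rounding changes a summand by at most $2\pi k\lambda^{-12}\le\lambda^{-9}/2$. By Hoeffding's inequality, a share is decoded incorrectly with probability at most $\exp(-N\lambda^{-18}/8)=e^{-\lambda^2/8}$. A union bound over the $L$ shares finishes the proof. ∎

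### A.3 Proof of recovery in Theorem 1

Let the adversary $\mathcal D$ have outputs in $\{\pm1\}$. For a uniform message, the shares are independent uniform bits. Put
$$
\Delta(A_1,\dots,A_L)=\mathbb E\big[(-1)^{\mu_1+\dots+\mu_L}\,\mathcal D\mid A_1,\dots,A_L\big].
$$
By hypothesis, $\mathbb E|\Delta|\ge\delta:=\lambda^{-C}$ for a constant $C$ and all $d$ under consideration. Let $\nu$ be the law of $A$ conditional on $q_A(v)\le7K$.

*Step 1: Almost every key is useful.* Call $A$ *useful* if
$$
\mathbb E\big[|\Delta|\mid A_i=A\big]\ge\frac{\delta}{2L}\quad\text{for some }i.
$$
Suppose that the keys that are not useful have $\nu$-measure at least $1/d$. Splitting according to whether all $L$ keys are useful gives
$$
\delta\le\mathbb E|\Delta|\le(1-1/d)^L+L\cdot\frac{\delta}{2L}\le e^{-\lambda}+\frac\delta2 .
$$
This is impossible, so $\nu(\text{useful})\ge1-1/d$.

*Step 2: Isolate one packet.* Fix a useful $A$, and sample a *context* as follows.

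- Choose $i\in[L]$ and $t\in[N]$ uniformly, and set $A_i=A$.
- For every other block, generate a key from $\nu$, a uniform share, and its packets.
- In block $i$, generate packets $1,\dots,t-1$ for the bit $0$ and packets $t+1,\dots,N$ for the bit $1$.
- Choose the set $J$ of packet $t$ and the random coins of $\mathcal D$.

None of this requires $v$. Let $F(c)$ be the output of $\mathcal D$ when packet $t$ consists of $J$ and the rounding of $c$. Let $G=\int F\,(p_{0,J}-p_{1,J})$. The average over $t$ telescopes, giving
$$
\mathbb E\big[(-1)^{\sum_{j\ne i}\mu_j}\,G\mid i,A_1,\dots,A_L\big]=\frac{2\Delta}{N}.
$$
Thus $\mathbb E|G|\ge\delta/(L^2N)=:2\eta$. Since $|G|\le2$, a context has $|G|\ge\eta$ with probability at least $\eta/2$. Note that $\eta=e^{-O(K)}$.

*Step 3: Find a large coefficient.* Suppose that (S.1) holds and $|G|\ge\eta$. By Cauchy–Schwarz and Parseval, the frequencies outside $T$ contribute at most $2e^{-\Lambda/2}$ to (S.3). This is at most $\eta/2$, because $\Lambda/K\to\infty$. Hence some $z\in O_J\cap T$ satisfies
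$$
|\hat F(z)|\ge\tau:=\eta e^{-3K}/4 .
$$
Write $z=mv+u$ as in the definition of $T$. Since $z\in O_J$, we have $\|z\|^2\ge h>R$. Therefore $m\ne0$ and $v=(z-u)/m$.

*Step 4: Define the estimator.* Form $A$ from the data. Sample $\lceil4d/\eta\rceil$ independent contexts, and apply Lemma A.3 with threshold $\tau$ to each. For every listed $z$, every integer $m$ with $1\le|m|\le d$, and every integer $u$ with $\|u\|^2\le R$, form $v'=(z-u)/m$. Return the first candidate that satisfies
$$
v'\in\mathcal V_k\quad\text{and}\quad q_A(v')\le7K. \tag{S.4}
$$
If there is none, return nothing. The running time is $e^{O(K)}$.

With probability at least $1-e^{-n/8}-1/d-e^{-\Lambda}$, the key is useful, $q_A(v)\le7K$, and (S.1) holds. On this event, each context produces $v$ as a candidate with probability at least $\eta/4$. Some vector is therefore returned, except with probability $e^{-d}$.

Any $v'$ satisfying (S.4) has $e^{-2q_A(v')}\ge e^{-14K}>e^{-\Lambda}$. By (S.1) it lies in $T$, so $v'=mv+u$ with $\|u\|^2\le R$. Comparing norms gives
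$$
\big||m|-1\big|\sqrt k\le\sqrt R<\sqrt k .
$$
Thus $m=\pm1$, and the estimator succeeds.

Finally, suppose that the data have law $\mathcal N(0,I_d)^{\otimes n}$. Then (S.2) holds with probability $1-o(1)$. Since $k>R$, it rules out every vector satisfying (S.4). ∎

## B Proofs of the remaining results

### B.1 Proofs of Corollaries 1 and 2

For Corollary 1, we only need to check Condition 2. Case 1 follows from (2). In cases 2, 3 and 4, the quantity $k\varepsilon^{n/d}$ is at most $k^{1-\alpha}$, $e$ and $1$, respectively. The quantity $k\varepsilon$ is $1$ in case 2 and $o(1)$ in the other two. Hence $k\varepsilon\log(ed/K)=o(K)$ in each case.

For Corollary 2, we check Condition 1.

*Regression.* Let $\Sigma$ be the covariance of $(x,y)$. Then $v^\top\Sigma v=\sigma^2=\varepsilon k$. Cauchy interlacing gives $\lambda_2(\Sigma)\ge\lambda_{\min}(\Gamma)\ge c_0$.

*Sparse CCA.* The joint covariance has eigenvalue $\varepsilon$ with eigenvector $v$. Its other eigenvalues are $1$ and $2-\varepsilon$.

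*Clustering.* Let $X\in\mathbb R^{d\times p}$ be the data matrix. Whitening and rotating its rows does not change its column space. That space is therefore spanned by
$$
\xi=v+g_1/\sqrt{\mathrm{SNR}},\quad g_2,\ \dots,\ g_p,
$$
where the $g_j$ are independent standard normal vectors. Given $(v,\xi)$, its orthogonal complement is a uniform $n$-dimensional subspace of $\xi^\perp$.

Let the rows of $Q$ be a uniformly random orthonormal basis of this complement. Let $H$ be an independent $n\times n$ standard Wishart matrix with $d-1$ degrees of freedom. The matrix $Z=H^{1/2}Q$ can be computed from $X$. By the polar decomposition of a Gaussian matrix, its rows are conditionally i.i.d. $\mathcal N(0,\Sigma)$, where $\Sigma=I_d-\xi\xi^\top/\|\xi\|^2$.

We have $\lambda_2(\Sigma)=1$. On the event $\|g_1\|^2\le2d$, which has probability $1-o(1)$, we also have
$$
v^\top\Sigma v\le\|v-\xi\|^2\le\varepsilon d .
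$$
Apply Theorem 1 to the prior conditioned on this event. An estimator for $Z$ then gives an estimator for $X$ with the same limiting success probability. ∎

### B.2 Proof of Proposition 1

Let $v,v'$ be independent and uniform on $\mathcal V_k$, and let $H$ be the size of the intersection of their supports. Expand $H^j$ as a sum over $j$-tuples of indices in $\operatorname{supp}v$. Each successive index either repeats an earlier one, in at most $j$ ways, or is new and lies in $\operatorname{supp}v'$ with conditional probability at most $k/d$. Hence $\mathbb EH^j\le(k^2/d+j)^j$. Averaging over the signs gives
$$
\mathbb E\big(\langle v,v'\rangle/k\big)^{2j}\le(2j-1)!!\,\big(1/d+j/k^2\big)^j. \tag{S.5}
$$

For model (1), the low-degree formula of [6] reads
$$
\mathrm{LD}(D)=\sum_{j\le D/2}\binom{n/2+j-1}{j}\,\mathbb E\big((1-\varepsilon)\langle v,v'\rangle/k\big)^{2j}.
$$
By (S.5) and $(2j-1)!!\le2^jj!$, the $j$th term is at most
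$$
\big[(n+2j)(1/d+j/k^2)\big]^j\le\big[(\alpha+2c)(1+c)\big]^j .
$$
This is summable for small $c$.

For sparse CCA, we use the rank-one Hermite identity of [32, Appendix D]. Let $U,V$ be jointly Gaussian standard vectors with cross-covariance $rt^\top$. For normalized Hermite polynomials with multi-indices $\iota,\jmath$, the identity states that
$$
\mathbb E\,h_\iota(U)h_\jmath(V)=\frac{m!}{\sqrt{\iota!\,\jmath!}}\,r^\iota t^\jmath\quad\text{if }|\iota|=|\jmath|=m,
$$
and that the expectation is zero otherwise. The multinomial theorem and independence of the observations give
$$
\mathrm{LD}(D)=\sum_{m\le D/2}\binom{n+m-1}{m}(1-\varepsilon)^{2m}\,\mathbb E\langle u_1,u_1'\rangle^m\,\mathbb E\langle u_2,u_2'\rangle^m .
$$
The odd terms vanish. By (S.5) and $((2j-1)!!)^2\le(2j)!$, the term with $m=2j$ is at most $[(n+2j)(1/p+j/s^2)]^{2j}$. This is again summable for small $c$. ∎

### B.3 Proofs of Theorem 2 and Corollary 3

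Take $A^\circ=Z$ and round it as before. Let $P_\mu$ be the law of $N$ independent rounded packets for $\mu$. Both laws have sampling circuits of size $e^{O(K)}$.

In case 1 of the theorem, $q_{A^\circ}(v)\le5K$. Inequality (S.6) below then gives $q_A(v)\le7K$. By Section A.2, $\mathrm{TV}(P_0,P_1)=1-o(1)$.

In case 2, (S.2) holds with probability $1-o(1)$. Every $z\in O_J$ has $\|z\|^2>R$, so Parseval gives $\|p_{0,J}-p_{1,J}\|_{L^2}\le2e^{-\Lambda/2}$ for all $J$. Thus $\mathrm{TV}(P_0,P_1)\le Ne^{-\Lambda/2}=o(1)$.

Deciding whether two sampling circuits are at total variation distance at most $1/3$ or at least $2/3$ is in $\mathrm{SZK}$ [31], and $\mathrm{SZK}\subseteq\mathrm{AM}\cap\mathrm{coAM}$ [3, 16]. The Arthur–Merlin protocol for closeness, with its error reduced by repetition, proves the theorem.

For the corollary, we may assume $\gamma\ge1/d$. Take $k=d$, $n=d-p$, $\varepsilon=3\gamma^2$ and $K=C_0\log d$. Then $d\varepsilon=o(1)$ and $d\varepsilon^{n/d}\le e^2d\varepsilon$, so Condition 2 holds.

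Given a subspace $V$, the verifier samples $Z=H^{1/2}Q$. Here the rows of $Q$ are a uniform orthonormal basis of $V^\perp$, and $H$ is an independent standard Wishart matrix with $d$ degrees of freedom. If $V$ is uniform, then $Z$ is standard Gaussian. For every $V$, we have $\|Z\|_{\rm op}\le3\sqrt d$ with probability $1-o(1)$. On that event, any $v\in\{\pm1\}^d$ within distance $\gamma\sqrt d$ of $V$ satisfies
$$
\|Zv\|^2\le9\gamma^2d^2\le4\varepsilon kn .
$$
Theorem 2 now applies. ∎

## C Proofs of the technical lemmas

### C.1 Proof of Lemma A.1

In this proof $\alpha=n/d$. Let $B(j)$ be the number of $u\in\mathbb Z^d$ with $\|u\|^2\le j$, and set
$$
\Psi(j)=j\log\frac{3ed}{j},\qquad \Phi(j)=\frac n2\log\Big(1+\frac{\kappa bj}{n}\Big).
$$

*Counting.* An integer vector has $\|u\|_1\le\|u\|^2$. For integers $1\le j\le d$, this gives $B(j)\le\binom{2d+j}{j}\le e^{\Psi(j)}$. Since $\Psi$ is increasing on $(0,d]$, the bound holds for all real $j\in(0,d]$. Moreover,
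$$
\Psi(R)=K\big(1+\log(3\ell)/\ell\big)\in[K,2K].
$$
This proves the first claim.

For $j\ge d$, the unit cubes centered at the counted points lie in a ball of radius $\frac32\sqrt j$. The unit ball has volume at most $(2\pi e/d)^{d/2}$, so $B(j)\le(40j/d)^{d/2}$.

*Short vectors.* We first note that $\alpha\log b\to\infty$. For $\alpha\ge1/2$, this follows from $b\to\infty$. For $\alpha<1/2$, the inequality $a\ge\varepsilon^\alpha$ gives $b\ge\varepsilon^{-1/2}$, and hence $\alpha\log b\ge\frac12\log(1/a)$.

We claim that $M:=\inf_{R\le j\le d}\Phi(j)/\Psi(j)\to\infty$. There are three cases.

- If $\kappa bj\le n$, then $\Phi(j)\ge\kappa bj/4$ and $\Psi(j)\le j\Psi(R)/R\le2\ell j$. The ratio is at least $\kappa b/(8\ell)$.
- If $\kappa bj>n$ and $j\le d/\sqrt b$, then $\Phi(j)\ge n/4$. The ratio is at least $\alpha\sqrt b/(4\log(3e\sqrt b))$.
- If $j>d/\sqrt b$, then $\Phi(j)\ge\frac n2\log(\kappa\sqrt b)$ and $\Psi(j)\le3d$. The ratio is at least $\frac\alpha6\log(\kappa\sqrt b)$.

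The first bound diverges by Condition 2. The other two diverge because $\alpha\log b\to\infty$. The terms of $S$ with $R<\|u\|^2\le d$ therefore sum to at most
$$
\sum_{R<j\le d}e^{\Psi(j)-\Phi(j)}\le d\,e^{-(M-1)K}.
$$

*Long vectors.* Let $j=xd$ with $x>1$. Since $\kappa\le1$ and $j/n\ge x$,
$$
B(j)\,e^{-\Phi(j)}e^{-aj/4}\le\big[40\kappa^{-1}b^{-\alpha}x^{1-\alpha}e^{-ax/2}\big]^{d/2}.
$$
We have $x^{1-\alpha}e^{-ax/2}\le2a^{\alpha-1}$ and $b^{-\alpha}a^{\alpha-1}=\varepsilon^\alpha/a\le1/C_0$. The bracket is thus at most $80/(\kappa C_0)=2/15<e^{-2}$. The terms of $S$ with $\|u\|^2>d$ sum to at most
$$
e^{-d}\sum_{j\ge1}e^{-aj/4}\le\frac4a\,e^{-d}\le d\,e^{-d}.
$$

Take $\Lambda=\frac13\min\{(M-1)K,\,d\}$. Since $M\to\infty$ and $K=o(d)$, we have $\Lambda/K\to\infty$. ∎

### C.2 Proof of Lemma A.2

*Control of rounding.* We have $\|A-A^\circ\|_{\rm op}\le\sqrt{n\varepsilon}/10$. The triangle inequality gives
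$$
\big|\sqrt{q_A(z)}-\sqrt{q_{A^\circ}(z)}\big|\le\sqrt a\,\|z\|/10\le\sqrt{q_{A^\circ}(z)}/10 .
$$
Consequently,
$$
0.81\,q_{A^\circ}\le q_A\le1.21\,q_{A^\circ}. \tag{S.6}
$$
In particular, $e^{-2q_A}\le e^{-q_{A^\circ}}$.

*Control of $q_A(v)$.* Condition on $(v,\Sigma)$. The rows of $A^\circ$ have covariance $\Sigma'=\Sigma+\varepsilon I_d$, and $v^\top\Sigma'v\le2\varepsilon k$. Since $\mathbb P(\chi_n^2>2n)\le e^{-n/8}$, we have $q_{A^\circ}(v)\le ak+4b\varepsilon k=5K$ with the stated probability. By (S.6), $q_A(v)\le7K$.

*Control of the covariance.* Let $\phi$ be a unit eigenvector for the smallest eigenvalue of $\Sigma$. Then $\Sigma\succeq c_0(I_d-\phi\phi^\top)$. The angle $\vartheta$ between $v$ and $\phi$ therefore satisfies $\sin^2\vartheta\le\varepsilon/c_0$. The projections onto the two lines differ by $|\sin\vartheta|$ in operator norm. Hence, for every $z$,
$$
\operatorname{dist}(z,\mathbb Rv)^2\le2\operatorname{dist}(z,\mathbb R\phi)^2+2\|z\|^2\sin^2\vartheta\le\kappa^{-1}z^\top\Sigma'z. \tag{S.7}
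$$

*Control of the sum.* For $z\in\mathbb Z^d$, let $m$ be an integer nearest to $\langle z,v\rangle/k$. Put $u=z-mv$ and $t=\langle u,v\rangle/k\in[-\frac12,\frac12]$. Since $u$ is an integer vector, $k|t|\le\|u\|_1\le\|u\|^2$. Therefore
$$
\operatorname{dist}(z,\mathbb Rv)^2=\|u\|^2-kt^2\ge\frac{\|u\|^2}{2},
$$
and
$$
\|z\|^2=\operatorname{dist}(z,\mathbb Rv)^2+k(m+t)^2\ge\frac{\|u\|^2}{2}+\frac{km^2}{4}.
$$
The Laplace transform of $\chi_n^2$ and (S.7) now give
$$
\mathbb E\,e^{-q_{A^\circ}(z)}=e^{-a\|z\|^2}\Big(1+\frac{2b\,z^\top\Sigma'z}{n}\Big)^{-n/2}\le e^{-Km^2/4}\,e^{-a\|u\|^2/2}\Big(1+\frac{\kappa b\|u\|^2}{n}\Big)^{-n/2}.
$$
If $z\notin T$, then $\|u\|^2>R$ or $|m|>d$. Using $\sum_me^{-Km^2/4}\le2$ and Lemma A.1, we obtain
$$
\mathbb E\sum_{z\notin T}e^{-q_{A^\circ}(z)}\le2S+e^{2K}\sum_{|m|>d}e^{-Km^2/4}\le4d\,e^{-3\Lambda}+e^{-d}\le e^{-2\Lambda}.
$$
Markov's inequality proves (S.1).

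In part 2, $\mathbb E\,e^{-q_{A^\circ}(z)}\le e^{-a\|z\|^2}(1+2b\|z\|^2/n)^{-n/2}$. The expected sum over $\|z\|^2>R$ is at most $S\le e^{-2\Lambda}$, and (S.2) follows in the same way. ∎

### C.3 Proof of Lemma A.3

For a prefix $s\in\mathbb Z^j$, let $W(s)$ be the sum of $|\hat F(z)|^2$ over all $z$ that begin with $s$. Parseval's identity in the last $d-j$ coordinates gives
$$
W(s)=\mathbb E\big[F(x,y)\,F(x',y)\cos(2\pi\langle s,x-x'\rangle)\big],
$$
where $x,x'\in\mathbb T^j$ and $y\in\mathbb T^{d-j}$ are independent and uniform.

Start from the empty prefix. At each level, extend every retained prefix by each integer in $[-2d,2d]$. Estimate $W$ to accuracy $\tau^2/4$ by sampling, and retain the extensions whose estimate is at least $\tau^2/2$. Abort if more than $4/\tau^2$ are retained.

Suppose that all estimates are accurate. Every retained prefix then has weight at least $\tau^2/4$. The weights at one level sum to at most one, so the procedure does not abort. Every prefix of a vector with $|\hat F(z)|\ge\tau$ has weight at least $\tau^2$, and is therefore retained.

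There are $O(d^2/\tau^2)$ estimates. By Hoeffding's inequality, $O(\tau^{-4}\log(d/\tau))$ samples per estimate make all of them accurate with probability at least $1/2$. ∎
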